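\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center} {\bf Knuth Shuffles, Cycle Type, and the Plancherel Measure of the Symmetric Group}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}


\bigskip

{\bf Abstract}: We show that the RSK shape of a random permutation with a prescribed cycle type is close in total variation to the Plancherel measure, provided that at most $n^{1/10-\eps}$ of its cycles have length below an absolute constant. The same is true of the whole insertion tableau. Hence every limit law for the Plancherel measure, including the discrete sine process in the bulk, holds for random $n$-cycles, for the Ewens measures, and for many classes with a linear number of cycles. The proof lifts the problem to the symmetric group and analyzes a shuffle which erases the cycle type while preserving the tableau.

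\section{Introduction}

The Robinson-Schensted-Knuth (RSK) correspondence sends a permutation $\sigma \in S_n$ to a pair $(P(\sigma),Q(\sigma))$ of standard Young tableaux with a common shape $\lambda$. When $\sigma$ is uniform, $\lambda$ has the Plancherel distribution, which is understood at every scale. There is a limit shape, with Gaussian fluctuations given by Kerov's central limit theorem \cite{IO}. The longest rows converge to the Airy ensemble \cite{BDJ}, \cite{BOO}, \cite{J}. In the bulk, the boundary of $\lambda$ converges locally to the discrete sine process \cite{BOO}. The book \cite{Ro} is a good introduction.

It is natural to ask how much of this survives when the cycle type of $\sigma$ is prescribed, or more generally when the law of $\sigma$ is only assumed invariant under conjugation. For involutions there are exact formulas, and the limit laws differ from the uniform case \cite{BR}. For general cycle types no such formulas are known. Kammoun \cite{K1} proved the Airy limit when there are $o(n^{1/6})$ cycles. In \cite{K2} he weakened this to a condition which still allows only $o(n^{1/6})$ cycles of any bounded length. Dubach \cite{Du} found the limit shape for all cycle types, confirming a conjecture of Kammoun.

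This leaves open the behavior in the bulk, a question which we believe is also due to Kammoun. We know of no result on it, even for a uniformly chosen $n$-cycle. The difficulty is that the sine process describes individual steps of the boundary of $\lambda$. The method of \cite{K1}, \cite{K2} merges cycles by transpositions, and a single transposition may already move many of these steps.

Our approach comes from Fulman's paper \cite{F}. To study a deformation of the Plancherel measure for which RSK gives no formula, he lifted it to a shuffle on $S_n$ and bounded its total variation distance \[ \|\mu_1-\mu_2\| = \max_A |\mu_1(A)-\mu_2(A)| \] from a better understood shuffle. Such a bound transfers all statistics at once. In our problem the obvious lift is useless, since the uniform measure on a conjugacy class is nearly singular with respect to the uniform measure on $S_n$. But one is free to choose another lift. Cut the deck into short packets of consecutive cards, and rearrange each packet at random without changing its insertion tableau. We call this a Knuth shuffle. It does not change $P(\sigma)$, and we will see that it removes the evidence of the cycle type.

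The main result (Theorem \ref{main}) is as follows. There are absolute constants $k_0$ and $\delta>0$ such that if $\sigma$ is uniform in a conjugacy class with $N$ cycles of length at most $k_0$, and $\upsilon$ is uniform in $S_n$, then for each $\eps>0$ and all large $n$, \[ \| \mathrm{Law}(P(\sigma)) - \mathrm{Law}(P(\upsilon)) \| \leq N n^{-1/10+\eps} + n^{-\delta}. \] Nothing is assumed about the longer cycles, and there may be a linear number of them. For conjugation invariant permutations with at most $n^{1/10-\eps}$ short cycles this settles the question in the bulk, together with every other question about limiting distributions of $\lambda$ or of $P$. It also shows that the cycle type and the insertion tableau of a uniform permutation are asymptotically independent. The closest earlier statement of this kind that we know concerns the descent set, which is a much coarser function of the tableau $Q$. Using \cite{GR}, Elizalde and Troyka \cite{ET} showed that for almost all descent sets the proportion of $n$-cycles is asymptotic to $1/n$.

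Some condition on short cycles is needed. For instance $3\sqrt{n}$ fixed points force $\lambda_1 \geq 3\sqrt{n}$, and the shape of a fixed point free involution has only even columns. Nor can the theorem hold for the pair $(P,Q)$, which determines $\sigma$. However we do not find the sharp condition. The proof gives $k_0=10^7$ and $\delta=10^{-8}$, and it says nothing about, for example, a product of $n/3$ disjoint $3$-cycles. For the longest rows alone, \cite{K1} tolerates more short cycles than we do.

The paper is arranged as follows. Section \ref{known} collects known facts about tableaux and characters. Section \ref{knuth} constructs the Knuth shuffle and shows that it is unlikely to put prescribed cards in prescribed positions. Section \ref{long} treats classes with only long cycles. There we use characters as in \cite{DS} and a truncated second moment as in \cite{Se}; the new point is that the shuffle depends on the deck to which it is applied. Section \ref{short} removes the short cycles one at a time, proves the main theorem, and gives its corollaries.

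\section{Tableaux and Characters} \label{known}

This section fixes notation and states the known results that we use. For the facts about RSK see \cite{Fu} and \cite{Ro}.

We regard $\sigma$ as the word $\sigma(1)\cdots\sigma(n)$ and compose from right to left, so that $\sigma\tau$ is a rearrangement of positions. The pattern of a word of $\ell$ distinct numbers is the element of $S_\ell$ with the same relative order. By Knuth's theorem, replacing consecutive letters of a word by a rearrangement with the same insertion tableau does not change the insertion tableau of the word.

The content of a box is its column number minus its row number. When $z$ is inserted into a fixed tableau, the content of the new box is a weakly increasing function of $z$. When distinct letters $z,z'$ are inserted in succession, the second new box has smaller content than the first if $z'<z$, and larger content otherwise.

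Let $f^\lambda$ be the number of standard tableaux of shape $\lambda$. If $\lambda$ is obtained from $\mu$ by adding a box of content $x$, put \[ p_\mu(x)=\frac{f^\lambda}{|\lambda| f^\mu}. \] Put $p_\mu(x)=0$ if no box of content $x$ can be added, and let $F_\mu(u)=\sum_{x \leq u}p_\mu(x)$. When independent uniform letters from $[0,1]$ are inserted, the shapes form a Markov chain with transition probabilities $p_\mu$ and Plancherel marginals. The contents of the addable and the removable boxes of $\mu$ strictly interlace. Writing $S=\{\mu_j-j : j \geq 1\}$, the hook formula gives, for addable $x$,
\begin{equation} \label{hook}
\frac{1}{p_\mu(x)} = \prod_{r \geq 1:\ x+r \in S} \left(1+\frac1r\right) \prod_{r \geq 1:\ x-1-r \notin S} \left(1+\frac1r\right).
\end{equation}
This implies the following {\it update rule}. Adding a box of content $c$ removes the atom of $p_\mu$ at $c$, multiplies every other atom $p_\mu(x)$ by $r^2/(r^2-1)$ where $r=|x-c| \geq 2$, and may create atoms at $c \pm 1$. Since the total mass stays $1$, the new atoms are at most $p_\mu(c)$, and $F_\mu$ changes by at most $p_\mu(c)$ at every point.

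Suppose that $\mu$ is Plancherel distributed and its size is Poisson with mean $\theta$. By \cite{BOO} and \cite{J}, $S$ is then a determinantal point process on $\mathbb{Z}$ with a symmetric kernel, and
\begin{equation} \label{bessel}
\varrho(x) := \Pr(x \in S) = \sum_{j \geq 1} J_{x+j}(2\sqrt{\theta})^2,
\end{equation}
where $J$ is the Bessel function. The complement of $S$ is also determinantal with a symmetric kernel. For any such process $X$, and any finitely supported function $b>-1$ of constant sign, the inequality $\det(I+A) \leq e^{\tr A}$ gives
\begin{equation} \label{det}
\E \prod_{x \in X}(1+b(x)) \leq \exp \sum_x b(x)\Pr(x \in X).
\end{equation}

Next let $\chi$ be an irreducible character of $S_n$. Theorem 1.1 of Larsen and Shalev \cite{LaS} has the following special case. Given $\eps>0$ and $n$ large in terms of $\eps$, if at most $n^x$ points ($0 \leq x \leq 1$) lie in cycles of $\sigma$ of length less than $k$, then
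\begin{equation} \label{LS}
|\chi(\sigma)| \leq \chi(1)^{x+(1-x)/k+\eps}.
\end{equation}
Liebeck and Shalev \cite{LiS} proved that for fixed $s>0$,
\begin{equation} \label{zeta}
\sum_{\chi:\ \chi(1)>1} \chi(1)^{-s} = O(n^{-s}).
\end{equation}

Finally we need Maurey's inequality \cite{M}. If a function of a uniform element of $S_n$ changes by at most $L$ under multiplication by a transposition, then it differs from its mean by more than $u$ with probability at most $2\exp(-cu^2/(nL^2))$, where $c>0$ is absolute.

\section{Knuth Shuffles} \label{knuth}

In this section $\eps>0$ is fixed, $n$ is large, and $\kappa=n^{\eps/4}$. A probability is called negligible if it is $O(n^{-A})$ for every $A$, uniformly in the sizes $i,\ell \leq n$ which appear below. A partition $\mu$ is called {\it regular} if every nonzero $p_\mu(x)$ satisfies \[ \kappa^{-1} \leq p_\mu(x)\sqrt{|\mu|+1} \leq \kappa. \]

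\begin{lemma} \label{regular} For $0 \leq i \leq n$, a Plancherel partition of $i$ is regular except with negligible probability. \end{lemma}

\begin{proof} Let $\theta=i+1$. A Poisson variable of mean $\theta$ equals $i$ with probability at least a constant times $n^{-1/2}$. So it suffices to show, for the Poissonized measure, that all nonzero $p_\mu(x)\sqrt\theta$ lie in $[\kappa^{-1},\kappa]$ except with negligible probability.

Let $L=\lceil \sqrt{\theta}\log n \rceil$. Counting monotone subsequences shows that $\mu$ has a row or column of length at least $L$ with probability at most $2\theta^L/L!^2$, which is negligible. Otherwise every addable $x$ has $|x| \leq L$ and $1/p_\mu(x)=Z_x$, where $Z_x$ denotes the right side of (\ref{hook}) restricted to $r \leq 2L$.

Fix an integer $x$ and put $\Delta_r=\varrho(x-1-r)-\varrho(x+r)$. By the Cauchy-Schwarz inequality and (\ref{det}), for each fixed real $s$,
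\begin{align*}
\E Z_x^s & \leq \exp\left( \frac12 \sum_{r \leq 2L} \left((1+1/r)^{2s}-1\right)(1-\Delta_r) \right)\\
& \leq C_s \exp\left( s \sum_{r \leq 2L} \frac{1-\Delta_r}{r} \right).
\end{align*}
By (\ref{bessel}), $\Delta_r$ is the sum of $2r+1$ consecutive numbers $J_j(2\sqrt\theta)^2$. By Neumann's addition theorem these numbers form a probability distribution on $\mathbb{Z}$ with characteristic function $J_0(4\sqrt\theta \sin(\phi/2))$. Esseen's concentration inequality and the bound $|J_0(y)| \leq y^{-1/2}$ give \[ \Delta_r \leq Cr\int_0^{1/r} |J_0(4\sqrt\theta\sin(\phi/2))|\,d\phi \leq C' (r/\sqrt\theta)^{1/2}. \] Use this for $r \leq \sqrt\theta$, and $0 \leq \Delta_r \leq 1$ for larger $r$. Then \[ \sum_{r \leq 2L}(1-\Delta_r)/r=\log\sqrt\theta+O(\log\log n), \] so $\E (Z_x/\sqrt\theta)^s \leq (\log n)^{O_s(1)}$. Now apply Markov's inequality with large positive and large negative $s$, and sum over $|x| \leq L$. \end{proof}

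For $\alpha \in S_\ell$, let $\lambda^i$ be the shape of its first $i$ letters and let $u_i$ be the content of the box $\lambda^i/\lambda^{i-1}$. Call $\alpha$ {\it typical} if $\lambda^0,\dots,\lambda^\ell$ are regular and
\begin{equation} \label{typ}
\left| \frac{\alpha(i)}{\ell}-F_{\lambda^i}(u_i) \right| \leq \kappa\, i^{-1/4} \qquad (1 \leq i \leq \ell).
\end{equation}
Lemma \ref{typical} is a quantitative form of the asymptotic determinism of RSK found by Romik and \'Sniady \cite{RS}. The scale $i^{-1/4}$ and the moment identity (\ref{moment}) come from work of Marciniak and \'Sniady \cite{MS}. We give a proof because we need very small error probabilities.

\begin{lemma} \label{typical} For $\ell \leq n$, a uniform $\alpha \in S_\ell$ is typical except with negligible probability. \end{lemma}

\begin{proof} Let $\alpha$ be the pattern of independent uniform letters $z_1,\dots,z_\ell$. By Lemma \ref{regular} it is enough to check (\ref{typ}) for a single $i$. We may assume $i>\kappa^4$, since otherwise it is trivial.

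Let $T$ be the insertion tableau of $z_1,\dots,z_{i-1}$, and condition on its shape $\mu$, assumed regular. The atoms of $p_\mu$ are at most $\eta=\kappa/\sqrt{i}<1$. For an integer $u$, the letters whose insertion into $T$ creates a box of content at most $u$ form an initial interval of $[0,1]$. Call its length $F_T(u)$. If $m$ further independent letters create boxes of contents $X_1,\dots,X_m$, then
\begin{equation} \label{moment}
\E F_T(u)^m = m!\, \Pr(u \geq X_1>\cdots>X_m),
\end{equation}
because the event says that these letters decrease and the first lies in that interval.

Suppose boxes of contents $x_1>\cdots>x_a$ have been added to $\mu$, and let $x=x_a-r$. If $r \geq 2$, the update rule shows that the current mass at $x$ is at most \[ p_\mu(x)\prod_{j \geq r}\frac{j^2}{j^2-1} = p_\mu(x)\frac{r}{r-1} \leq 2\eta. \] If $r=1$, it is at most the mass which $x_a$ had, hence at most $2\eta$ by induction. In both cases the mass is at most $p_\mu(x)+b(r)$, where $b(r)=2\eta/r$ for $r \leq 2n$ and $b(r)=0$ otherwise. Put $B=\sum_r b(r) \leq 3\eta\log n$. Then
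\begin{align*}
\E F_T(u)^m & \leq m! \sum_{u \geq x_1>\cdots>x_m} p_\mu(x_1)\prod_{a=2}^m \big(p_\mu(x_a)+b(x_{a-1}-x_a)\big)\\
& \leq m! \sum_{j} \binom{m}{j} B^j \frac{F_\mu(u)^{m-j}}{(m-j)!} \ \leq \ (F_\mu(u)+mB)^m,
\end{align*}
where $j$ counts the factors $b$ in a term of the expanded product.

Take $m=\lceil \eta^{-1/2} \rceil$. Since $F_T \leq 1$, Markov's inequality gives \[ \Pr\big(F_T(u)>F_\mu(u)+mB+\sqrt\eta\log^2 n\big) \leq e^{-\log^2 n}. \] The same argument with increasing letters applies to $1-F_T(u)$. So except with negligible probability, $|F_T(u)-F_\mu(u)| \leq 2\sqrt\eta\log^2 n$ for all $u$.

Now $F_T(u_i-1) \leq z_i \leq F_T(u_i)$. Using the bound on the atoms and the update rule, we get $|z_i-F_{\lambda^i}(u_i)| \leq 2\sqrt\eta\log^2n+2\eta$. By Hoeffding's inequality, $|\alpha(i)/\ell-z_i| \leq 2\ell^{-1/2}\log n$ except with negligible probability. As $\sqrt\eta=\kappa^{1/2}i^{-1/4}$, these two bounds imply (\ref{typ}). \end{proof}

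Call $\alpha$ {\it mobile} if it is typical and at least half of the permutations with the same insertion tableau are typical. Theorem \ref{spread} says that a random mobile permutation is hard to predict from its insertion tableau.

\begin{theorem} \label{spread} Let $n$ be large and $\ell \leq n$.
\begin{enumerate}
\item A uniform element of $S_\ell$ is mobile with probability at least $1-n^{-10}$.
\item Let $\alpha$ be mobile, and let $\alpha'$ be uniform among the mobile permutations with $P(\alpha')=P(\alpha)$. For every set $J$ of positions and all letters $y_i$, \[ \Pr(\alpha'(i)=y_i \mbox{ for all } i \in J) \leq \prod_{i \in J} n^{\eps} i^{-1/4}. \]
\end{enumerate}
\end{theorem}

\begin{proof} There are at most twice as many permutations which are not mobile as permutations which are not typical. So part 1 follows from Lemma \ref{typical}.

For part 2, first let $\alpha'$ be uniform among all permutations with $P(\alpha')=P(\alpha)$. Its recording tableau is uniform, and can be generated by removing boxes in the order $\ell,\ell-1,\dots,1$. Given the earlier removals, the chance of passing from $\lambda^i$ to $\mu$ by removing a box of content $x$ is $f^\mu/f^{\lambda^i}=1/(ip_\mu(x))$. This is at most $\kappa/\sqrt{i}$ if $\mu$ is regular.

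Suppose that $\alpha'$ is typical and $\alpha'(i)=y_i$. Then $\lambda^i$ and $\mu$ are regular, and $F_{\lambda^i}(x)$ is within $\kappa i^{-1/4}$ of $y_i/\ell$. By interlacing, the values of $F_{\lambda^i}$ at different removable contents differ by at least $\kappa^{-1}(i+1)^{-1/2}$. So at most $4\kappa^2 i^{1/4}$ boxes qualify, and the chance of removing one of them is at most $4\kappa^3 i^{-1/4}$. Multiply these conditional bounds over $i \in J$. Conditioning $\alpha'$ to be typical costs a factor of at most $2$, and $8\kappa^3 \leq n^\eps$. \end{proof}

We can now define the shuffle. Let $D \subset \{1,\dots,n-1\}$ be a set of {\it breaks}. Cut the word $\sigma$ after each position in $D$, and let $P_D(\sigma)$ be the list of insertion tableaux of the pieces. Breaks will be needed only in Section \ref{short}. Divide the positions into intervals, called {\it windows}, each lying within one piece.

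Call a window {\it active} if the pattern of $\sigma$ in it is mobile. (In Section \ref{long} we also impose a condition on the set of letters in the window.) A {\it Knuth shuffle} rearranges each active window independently as in part 2 of Theorem \ref{spread}, and leaves the other windows alone. Denote the result by $\sigma'$.

If $i$ is the $i^*$th position of its window, put $\pi_i=\min(1,n^\eps (i^*)^{-1/4})$. For a window $W$ of length at most $w$, and for a set $J$ of positions in active windows,
\begin{equation} \label{weights}
\sum_{i \in W}\pi_i \leq 2n^\eps w^{3/4}, \qquad \Pr(\sigma'(i)=y_i \mbox{ for all } i \in J \mid \sigma) \leq \prod_{i \in J}\pi_i.
\end{equation}

Let $U$ be the uniform measure on $S_n$. Norms of functions are taken with respect to $U$, and $\E_D$ denotes conditional expectation given $P_D$. Write $\|\mu_1-\mu_2\|_D$ for the total variation distance between the laws of $P_D$ under two measures. If $\mu_1$ has density $g$, then $\|\mu_1-U\|_D=\frac12\|\E_D(g-1)\|_1$.

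A Knuth shuffle picks a uniform element from the class of $\sigma$ under an equivalence relation, and $P_D$ is constant on the classes. So its transition operator $K$ is an orthogonal projection, and $\E_D K=\E_D$. Hence for every real function $\phi$, with $\sigma$ uniform,
\begin{equation} \label{second}
\|\E_D\phi\|_1^2 \leq \|K\phi\|_2^2 = \E\, \phi(\sigma)\phi(\sigma').
\end{equation}

\section{Long Cycles} \label{long}

In this section $\chi$ is an irreducible character of $S_n$, $d=\chi(1)$, and $H$ is a Young subgroup. Write $\E_H$ for the average over $H$.

We wish to apply (\ref{second}) to characters. Write $\sigma'=\sigma\tau$. If $\tau$ were independent of $\sigma$, the right side would be $\E\chi(\tau)/d$. Lemma \ref{holder} is a substitute for this formula when $\tau$ depends on the coset $H\sigma$.

\begin{lemma} \label{holder} For each coset $c=H\sigma$ let $\nu_c$ be a nonnegative measure on $H$. Let $t \geq 2$ be even, let $\sigma$ be uniform, and put \[ \Psi = \E \sum_{\tau_1,\dots,\tau_t} \nu_c(\tau_1)\cdots\nu_c(\tau_t) \frac{\chi(\tau_1\tau_2^{-1}\cdots\tau_{t-1}\tau_t^{-1})}{d}. \] Then \[ \left| \E \sum_\tau \nu_c(\tau)\chi(\sigma)\chi(\sigma\tau) \right| \leq \left( \Psi\cdot \E_H\chi^2 \right)^{1/t}. \] \end{lemma}

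\begin{proof} All irreducible representations of $S_n$ and of $H$ can be realized by real orthogonal matrices. Let $\rho$ afford $\chi$. Choose an orthonormal basis in which its restriction to $H$ is block diagonal, with $m_a$ copies of the irreducible representation $\rho_a$ of degree $d_a$. Let $M_a(\sigma)$ be the sum of the corresponding $m_a$ diagonal blocks of $\rho(\sigma)$. Then \[ \chi(h\sigma)=\sum_a \tr(\rho_a(h)M_a(\sigma)) \qquad (h \in H). \]

The positive semidefinite matrix $Y_a=M_a^{T}M_a/d_a$ depends only on $c$. Each block of $\rho(\sigma)$ has operator norm at most $1$, so $Y_a$ has operator norm at most $m_a^2/d_a$. Each entry of $M_a$ is a sum of $m_a$ distinct matrix coefficients of $\rho$, so Schur orthogonality on $S_n$ gives \[ v_a := \E \tr Y_a = m_ad_a/d, \qquad \sum_a v_a=1. \]

Put $R_a=\sum_\tau \nu_c(\tau)\rho_a(\tau)$. Since $\chi(\sigma\tau)=\chi(\tau\sigma)$, Schur orthogonality on $H$ shows that the expectation to be bounded is $\E\sum_a \tr(R_aY_a)$. Let $\psi_a=\tr\big((R_aR_a^T)^{t/2}\big)/d_a$. H\"older's inequality for Schatten norms, with exponents $t$ and $t/(t-1)$, gives \[ |\tr(R_aY_a)| \leq (d_a\psi_a)^{1/t} \left(\frac{m_a^2}{d_a}\right)^{1/t} (\tr Y_a)^{1-1/t}. \] Apply H\"older's inequality to the expectation, and then to the sum over $a$:
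\begin{align*}
\E\sum_a |\tr(R_aY_a)| & \leq \sum_a (m_a^2)^{1/t} (v_a\E\psi_a)^{1/t} v_a^{1-2/t}\\
& \leq \Big(\sum_a m_a^2\Big)^{1/t} \Big(\sum_a v_a \E\psi_a\Big)^{1/t}.
\end{align*}
The two sums on the right are $\E_H\chi^2$ and $\Psi$. \end{proof}

Lemma \ref{chars} will control the two factors.

\begin{lemma} \label{chars} The following hold for all large $n$ and all $\chi$.
\begin{enumerate}
\item If $H$ has $q \leq n^{1/10000}$ blocks, then $\E_H\chi^2 \leq 3d^{0.03}$.
\item If a random permutation $\xi$ fixes each set $J$ pointwise with probability at most $n^{-0.24|J|}$, then $\E|\chi(\xi)| \leq 2d^{0.93}$.
\end{enumerate}
\end{lemma}

\begin{proof} For part 1, let $Z(h)$ be the number of cycles of $h$, and let $M_0=240\log d/\log n$. We consider three ranges of $Z$.

If $Z \leq n^{1/80}$, then at most $n^{0.013}$ points lie in cycles of length less than $1000$, and (\ref{LS}) gives $\chi(h)^2 \leq d^{0.03}$.

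The permutation character of $S_n$ on the cosets of $H$ is at most $q^{Z}$. So by Frobenius reciprocity, the elements with $Z \leq M_0$ contribute at most $q^{M_0}\|\chi\|_2^2 \leq d^{0.024}$.

Finally let $M=\max(M_0,n^{1/80})$ and $y=n^{1/100}$. A block of size $m$ contributes the factor $\prod_{j \leq m}(1+(y-1)/j)$ to $\E_H y^Z$. Hence $\E_Hy^Z \leq e^{qy(1+\log n)} \leq e^M$, and \[ \Pr(Z>M) \leq (e/y)^M \leq n^{-M/120} \leq d^{-2}. \] So these elements contribute at most $1$.

For part 2, let $f$ be the number of fixed points of $\xi$. If $f \leq n^{0.85}$, then (\ref{LS}) with $k=2$ gives $|\chi(\xi)| \leq d^{0.93}$. Any larger value of $f$ has probability at most $\binom{n}{f}n^{-0.24f} \leq n^{-0.08f}$. It therefore suffices to show that \[ |\chi(\xi)| \leq d^{0.93}n^{0.07f}. \] This is trivial if $n^f \geq d$. Otherwise $f<n/2$, since $d \leq \sqrt{n!}$. Restrict $\chi$ to the group $S_{n-f}$ on the points moved by $\xi$. By Frobenius reciprocity each constituent has degree $d' \geq d/n^f$. By (\ref{LS}) its value at $\xi$ is at most $(d')^{0.93} \leq d'(n^f/d)^{0.07}$ in absolute value. Summing over the constituents proves the claim. \end{proof}

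Next we specify the shuffle. Assume $|D| \leq \sqrt{n}$, take $\eps=10^{-6}$ in Section \ref{knuth}, and put \[ w=\lfloor n^{1/30000} \rfloor, \qquad q=w^3, \qquad s=\frac{n}{2q^2}. \] Split $\{1,\dots,n\}$ into consecutive intervals $B_1,\dots,B_q$ whose sizes differ by at most one, and let $H$ be the Young subgroup with these blocks. Form the windows by cutting at the multiples of $w$, at the breaks, and at the ends of the blocks.

Say that position $i$ has {\it color} $b$ if $\sigma(i) \in B_b$. Knowing the colors of all positions is the same as knowing the coset $c=H\sigma$. We now call a window active only if its colors are distinct and its pattern is mobile. When the colors in a window are distinct they determine its pattern. Thus $\sigma'=\sigma\tau$, where $\tau$ lies in $H$ and its law depends only on $c$.

A {\it cell} of $c$ is the set of positions in a given block which have a given color. Put $\tilde\pi_i=\pi_i$ if the window of $i$ is active, and $\tilde\pi_i=1$ otherwise. Call $c$ {\it balanced} if each of its $q^2$ cells $A$ satisfies \[ |A| \geq s, \qquad \sum_{i \in A}\tilde\pi_i \leq w^{-1/5}|A|. \] Let $G$ be the union of the balanced cosets, and let $U_C$ be the uniform measure on a conjugacy class $C$.

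\begin{lemma} \label{balanced} For large $n$, the complement of $G$ has probability at most $1/n$ under $U$, and also under $U_C$ if $C$ has no fixed points. \end{lemma}

\begin{proof} Let $W$ be a window. Under either measure, $\sigma(W)$ meets $W$ with probability $O(w^2/n)$. Given that it does not, conjugation invariance shows that $\sigma$ restricts to a uniform injection from $W$ to its complement. So the colors in $W$ are within total variation distance $O(wq/n)$ of independent uniform colors.

For independent colors, the chance of a repetition given the color of one position is at most $w^2/q=1/w$. By part 1 of Theorem \ref{spread}, it follows that for $i$ in the block containing a cell $A$, \[ \Pr(i \in A)=\frac{1+o(1)}{q}, \qquad \E\, \tilde\pi_i 1_{i \in A} \leq \frac{\pi_i+2/w}{q}. \] A block contains at most $2n/(qw)$ windows. So by (\ref{weights}), \[ \E|A|=(1+o(1))\frac{n}{q^2}, \qquad \E\sum_{i \in A}\tilde\pi_i = O(n^\eps w^{-1/4}s)=o(w^{-1/5}s). \]

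Write $\sigma=x$ or $\sigma=x\sigma_0x^{-1}$, with $x$ uniform. Multiplying $x$ by a transposition changes $\sigma$ in at most four positions, so it changes $|A|$ and $\sum_A\tilde\pi_i$ by at most $4w$. Apply Maurey's inequality with $u=n^{2/3}=o(w^{-1/5}s)$ and sum over the cells. \end{proof}

Proposition \ref{contract} is the main estimate of this section.

\begin{prop} \label{contract} For all large $n$ and all $\chi$, $\ \|\E_D(1_G\chi)\|_1 \leq 2d^{-2\cdot 10^{-7}}$. \end{prop}

\begin{proof} By (\ref{second}), the square of the left side is at most \[ \E\, 1_G(\sigma)1_G(\sigma\tau)\chi(\sigma)\chi(\sigma\tau). \] Both indicators depend only on $c$ and $\tau$. So this has the form in Lemma \ref{holder}, where $\nu_c=0$ for unbalanced $c$, and $\nu_c$ is at most the law of $\tau$ for balanced $c$.

Let $H_c \subset H$ be the group of permutations which preserve every cell of $c$. Conjugation by $x \in H_c$ maps the coset $c$ to itself. Hence the average of $\chi(\sigma)\chi(\sigma\tau)$ over $\sigma \in c$ is unchanged when $\tau$ is replaced by $x\tau x^{-1}$, and we may replace $\nu_c$ by its average over these conjugations.

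Apply Lemma \ref{holder} with $t=10^5$. Then $\Psi$ is at most the maximum over balanced $c$ of $\E|\chi(\xi)|/d$, where $\xi=\omega_t\cdots\omega_1$. Here the $\omega_j$ are independent, and each is distributed as $\omega=x\tau^{\pm1}x^{-1}$ with $x$ uniform in $H_c$. Fix a balanced $c$. We need two properties of $\omega$.

First, $\omega$ fixes a set $J$ pointwise with probability at most $w^{-|J|/5}$. Indeed by (\ref{weights}) this probability is at most $\E\prod_{i \in x^{-1}J}\tilde\pi_i$. The set $x^{-1}J$ meets the cells in independent uniform subsets of fixed sizes, and Maclaurin's inequality applies in each cell.

Second, let $\gamma$ be an injection defined on a set $J$, with $\gamma(i) \neq i$ for all $i$. Then $\omega$ extends $\gamma$ with probability at most $(e^2/\sqrt{s})^{|J|}$. To see this, condition on $\tau$ and consider the graph with edges $i \to \gamma(i)$. Say it has $v \leq 2|J|$ vertices and $r$ components. There are no loops, so $v-r \geq |J|/2$. If $\omega$ extends $\gamma$, then $x^{-1}$ is determined on each component by its value at one chosen vertex, and that value lies in the cell of the vertex. Since $a(a-1)\cdots(a-j+1) \geq (a/e)^j$, any prescribed values of $x^{-1}$ on the $v$ vertices have probability at most $\prod e/|A|$, with one factor for each vertex and $A$ its cell. So the probability is at most $e^vs^{-(v-r)}$, as claimed.

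Now suppose that $\xi$ fixes $J$ pointwise, and put $\xi_j=\omega_j\cdots\omega_1$. Let $J_0$ consist of the points of $J$ fixed by every $\omega_j$. Place any other $i \in J$ in $J_j$, where $j$ is the last index with $\xi_j(i) \neq \xi_{j-1}(i)$. Then $\omega_j$ fixes $J_0$ pointwise, and for $i \in J_j$ it sends $\xi_{j-1}(i) \neq i$ to $i$. For a given partition of $J$ and given earlier factors, the chance of this is at most the geometric mean of our two bounds, namely $w^{-|J_0|/10}(es^{-1/4})^{|J_j|}$. Multiplying over $j$ and summing over partitions, \[ \Pr(\xi \mbox{ fixes } J \mbox{ pointwise}) \leq \left(w^{-t/10}+tes^{-1/4}\right)^{|J|} \leq n^{-0.24|J|}. \]

By Lemma \ref{chars}, $\Psi\cdot\E_H\chi^2 \leq 6d^{-0.04}$. Taking the power $1/(2t)$ finishes the proof. \end{proof}

From now on $k_0=10^7$ and $\delta=10^{-8}$.

\begin{theorem} \label{longthm} Let $n$ be large and $|D| \leq \sqrt{n}$. If all cycles of the class $C$ are longer than $k_0$, then $\|U_C-U\|_D \leq n^{-2\delta}$. \end{theorem}

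\begin{proof} The density of $U_C$ is $g=\sum_\chi \chi(C)\chi$. Write $g=1 \pm \sgn+\phi$, where $\phi$ collects the characters of degree greater than one. Then $|\phi| \leq g+2$, so Lemma \ref{balanced} gives $\|(1-1_G)\phi\|_1 \leq 3/n$. By (\ref{LS}), $|\chi(C)| \leq d^{1.5\cdot10^{-7}}$. Hence by Proposition \ref{contract} and (\ref{zeta}), \[ \|\E_D(1_G\phi)\|_1 \leq 2\sum_{\chi:\ \chi(1)>1}\chi(1)^{-5\delta}=O(n^{-5\delta}). \]

It remains to treat the sign. Choose at least $n/4$ disjoint triples of consecutive positions, each within a piece. In the first triple whose pattern is not monotone, exchange $132$ with $312$, or $213$ with $231$. This involution preserves $P_D$ and reverses the sign. It is defined outside a set of measure at most $3^{-n/4}$, so $\|\E_D\sgn\|_1 \leq 3^{-n/4}$. \end{proof}

\section{Short Cycles} \label{short}

Let $U^{(k)}$ be the law of the permutation obtained by choosing a uniform $k$-cycle $\gamma$ and permuting the other $n-k$ points uniformly. Its density $g(\sigma)$ is the number of points in $k$-cycles of $\sigma$. Lemma \ref{one} shows that the tableaux hardly notice the planted cycle.

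\begin{lemma} \label{one} Fix $k \geq 1$ and $0<\eps<1/40$. For large $n$ and $|D| \leq n^{1/5}$, \[ \|U^{(k)}-U\|_D \leq n^{-1/10+\eps}. \] \end{lemma}

\begin{proof} Let $w=\lfloor n^{4/5} \rfloor$ if $k=1$, and $w=\lfloor \sqrt{n} \rfloor$ otherwise. Form windows by cutting at the multiples of $w$ and at the breaks. Every window with a mobile pattern is active. There are at most $3n/w$ windows, so by (\ref{weights}) the average of the $\pi_i$ is $O(\beta)$, where $\beta=n^\eps w^{-1/4}$. Since $g \leq n$, the chance under $U^{(k)}$ that some window is inactive is at most $n^{-8}$.

Let $\E^*$ denote expectation when $\sigma$ has law $U^{(k)}$. By (\ref{second}), \[ \|\E_D(g-1)\|_1^2 \leq \E^* g(\sigma')-1. \] Let $V$ be the union of the windows which meet $\gamma$, so that $|V| \leq kw$. Condition on $\gamma$ and on the restrictions of $\sigma$ and $\sigma'$ to $V$. Outside $V$, $\sigma$ is a uniform bijection onto the unused letters, and hence so is $\sigma'$.

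The edges $i \to \sigma'(i)$ with $i \in V$ divide the $n$ points into cycles inside $V$ and $m=n-|V|$ paths. At most $|V|$ of the paths have more than one point. The rest of $\sigma'$ joins the paths according to a uniform permutation of $m$ objects. The expected number of $k$-cycles made from one-point paths is at most $1/k$. Any other path lies in a $k$-cycle with probability at most $k/m$. Thus if $X$ is the number of $k$-cycles of $\sigma'$ inside $V$, \[ \E^*g(\sigma')-1 \leq O(w/n)+k\,\E^*X. \] It suffices to prove that $\E^*X=O(n^{-1/5+\eps})$.

Suppose first that $k \geq 2$. A cycle counted by $X$ is supported in $V \cap \sigma(V)$. When all windows are active, (\ref{weights}) bounds the chance that $\sigma'$ contains a given cycle by the product of the $\pi_i$ over its support. Given $\gamma$, a set of $j$ points outside $\gamma$ lies in $\sigma(V)$ with probability at most $(|V|/n)^j$. Also \[ \frac{|V|}{n}\sum_{i \in V}\pi_i=O(\beta w^2/n)=O(\beta). \] The support of $\gamma$ is a uniform $k$-set. So by Maclaurin's inequality, the sum of $\prod\pi_i$ over its subsets of size $k-j$ has mean $O(\beta^{k-j})$. Summing over $j$ gives $\E^*X=O(\beta^k+n^{-7})=O(n^{-1/5})$.

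Now let $k=1$. The planted fixed point survives the shuffle with probability $O(\beta)=O(n^{-1/5+\eps})$. The rest of $\E^*X$ is
\begin{equation} \label{pairs}
\sum_W\ \sum_{i \neq j \in W}\Pr(\sigma(i)=i,\ \sigma'(j)=j),
\end{equation}
where $W$ runs over the windows and $\sigma$ is now uniform.

Fix $W$, of length $\ell$, and let $x_1<\cdots<x_\ell$ be its letters. They are independent of the pair of patterns $(\alpha,\alpha')$ of $\sigma$ and $\sigma'$ in $W$, which we index by the positions in $W$. Each of the two patterns is uniform. For $i \in W$ and $r$ with $\Pr(x_r=i)>0$, define \[ a(j,r')=\Pr(x_{r'}=j \mid x_r=i), \qquad Z_{i,r}=\sum_{j \in W,\ j \neq i}a(j,\alpha'(j)). \] For each $j \neq i$, the sum $\sum_{r'}a(j,r')$ is the conditional chance that $j$ is a letter of the window. It is at most \[ A_{i,r}=\frac{r-1}{i-1}+\frac{\ell-r}{n-i}, \] where $0/0$ is read as $0$. Suppose that $A_{i,r}>0$. Using $e^y \leq 1+2y$ on $[0,1]$ and expanding the product over $j$, \[ \E\exp(Z_{i,r}/A_{i,r}) \leq \sum_{b=0}^{\ell}\binom{\ell}{b}2^b\frac{(\ell-b)!}{\ell!} \leq e^2. \] So outside an event of probability $O(n^{-8})$, we have $Z_{i,r} \leq 10A_{i,r}\log n$ for all $i$ and $r$.

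The contribution of $i$ to (\ref{pairs}) is $\E[1_{\sigma(i)=i}Z_{i,\alpha(i)}]$. Given $\sigma(i)=i$, the mean of $A_{i,\alpha(i)}$ is at most $2(\ell-1)/(n-1)$. Hence (\ref{pairs}) is $O(n^{-1}w\log n)$, which completes the proof. \end{proof}

Theorem \ref{main} is the main result of the paper.

\begin{theorem} \label{main} Fix $\eps>0$ and let $n$ be sufficiently large. Let $C$ be a conjugacy class of $S_n$ with $N$ cycles of length at most $k_0$. Then the total variation distance between the laws of $P(\sigma)$ under $U_C$ and under $U$ is at most \[ Nn^{-1/10+\eps}+n^{-\delta}. \] The same bound holds for $Q(\sigma)$, and for the distance between the law of the RSK shape and the Plancherel measure. \end{theorem}

\begin{proof} We may assume that $N \leq n^{1/10}$ and $\eps<1/40$. Generate an element of $C$ by choosing its short cycles $\gamma_1,\dots,\gamma_N$ in turn, each uniformly on the unused points, and then choosing its long cycles. Let $\mu_j$ be the law obtained by stopping after $\gamma_j$ and permuting the unused points uniformly. Thus $\mu_0=U$.

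Condition on $\gamma_1,\dots,\gamma_j$. Relabel the unused points $1,\dots,n'$ in increasing order, and put a break between two consecutive ones if they were not adjacent originally. Then $n' \geq n/2$, and the set $D$ of breaks has size at most $k_0N \leq (n')^{1/5}$. By Knuth's theorem, $P(\sigma)$ is determined by $P_D$ of the permutation induced on the unused points.

For $j<N$, this induced permutation is uniform under $\mu_j$. Under $\mu_{j+1}$ it has law $U^{(k)}$ for some $k \leq k_0$. By Lemma \ref{one}, applied with $n'$ and $\eps/2$, the two laws of $P(\sigma)$ are within $n^{-1/10+\eps}$. For $j=N$, Theorem \ref{longthm} shows in the same way that the laws of $P(\sigma)$ under $\mu_N$ and $U_C$ are within $n^{-\delta}$. The triangle inequality proves the first assertion.

The others follow because $Q(\sigma)=P(\sigma^{-1})$, classes are closed under inversion, and $P$ determines the shape. \end{proof}

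We close with three corollaries. Say that a sequence of conjugation invariant random permutations $\sigma_n \in S_n$ has {\it few short cycles} if, for some $\eps>0$, the chance of having more than $n^{1/10-\eps}$ cycles of length at most $k_0$ tends to $0$.

Uniform $n$-cycles have this property. So do uniform products of $n/k$ disjoint $k$-cycles, for any $k>k_0$. So do the Ewens measures with parameter $\theta \leq n^{1/10-\eps}$, since they have at most $1+\theta(1+\log n)$ cycles on average. By \cite{N}, so does any fixed nontrivial reduced word in independent uniform permutations, since its number of cycles of each fixed length converges in distribution.

\begin{cor} \label{invariant} If $\sigma_n$ has few short cycles, then the total variation distance between the law of its RSK shape and the Plancherel measure tends to $0$. The corresponding statement holds for $P(\sigma_n)$. \end{cor}

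\begin{proof} Given its cycle type, $\sigma_n$ is uniform in a conjugacy class. Apply Theorem \ref{main} with $\eps/2$ and average. \end{proof}

Corollary \ref{bulk} answers the question about the bulk, and gives Kerov's theorem as well.

\begin{cor} \label{bulk} Let $\lambda$ be the RSK shape of $\sigma_n$, where $\sigma_n$ has few short cycles.
\begin{enumerate}
\item Let $x_n$ be integers with $x_n/\sqrt{n} \to 2\cos\phi$, where $0<\phi<\pi$. For every finite $X \subset \mathbb{Z}$, \[ \Pr\big(x_n+X \subset \{\lambda_j-j : j \geq 1\}\big) \to \det\left[\frac{\sin\phi(x-y)}{\pi(x-y)}\right]_{x,y \in X}, \] where the diagonal entries are $\phi/\pi$.
\item The variables $k^{-1/2}n^{k/2}\chi^\lambda((1\,2\cdots k))/f^\lambda$, for $k=2,3,\dots$, converge in finite dimensional distributions to independent standard normal variables.
\end{enumerate}
\end{cor}

\begin{proof} For the Plancherel measure these are proved in \cite{BOO} and \cite{IO} respectively. Now use Corollary \ref{invariant}. \end{proof}

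The last corollary concerns the uniform measure itself.

\begin{cor} \label{indep} For uniform $\sigma \in S_n$, the joint law of the cycle type and $P(\sigma)$ is within total variation distance $O(n^{-\delta})$ of the product of its marginals. \end{cor}

\begin{proof} This distance is the average over $C$ of the distance in Theorem \ref{main}, and the mean of $N$ is at most $\sum_{j \leq k_0}1/j$. \end{proof}

\end{document}
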